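\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{exam}[theo]{Example}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\knum}{\kappa_{\mathrm{num}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\subjclass[2020]{14E30, 14D07, 14D06, 32J25}

\begin{abstract}
The canonical bundle formula leads from varieties to generalized pairs, and for generalized pairs abundance is false. We show that it becomes true once the nef part is required to come from a variation of Hodge structure. More precisely, let the nef part of a projective generalized klt pair be a non-negative combination of Hodge line bundles of arbitrary polarized complex variations. If the adjoint divisor is pseudo-effective, then the pair has a minimal model on which this divisor is numerically semiample. We assume no lattice, no discreteness of the monodromy and no quasi-unipotence, and the nef part need not be numerically effective. For log canonical pairs with rational data we prove the equality of the Kodaira and numerical dimensions, up to numerical equivalence; semiampleness fails in that generality. The non-vanishing, Campana--Peternell and Schnell statements follow for all these pairs.
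\end{abstract}

\title[Abundance for variations of Hodge structure]{Canonical bundle formula and abundance for variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Schnell \cite{Schnell} reduced the Campana--Peternell conjecture \cite{CP} to non-vanishing and to a conjecture on algebraic fiber spaces $f\colon X\to Y$. Kim \cite{Kim} studied the latter through the canonical bundle formula. In this way it becomes a problem about a divisor $K_Y+B_Y+M_Y$ on the base, where $M_Y$ is a Hodge line bundle. Both conjectures are now theorems \cite{OAI-Schnell}. They follow from the recent solution of the abundance conjecture \cite{OAI-abundance}, which we will use in the following form. We work over the complex numbers.

\begin{theo}[\cite{OAI-abundance}, {\cite[Theorem 1.1]{HJL}}]\label{theo:GMM}
Let $(X,B)$ be an lc pair with real boundary, projective over a quasi-projective variety $Z$. If $K_X+B$ is pseudo-effective over $Z$, then $(X,B)$ has a good minimal model over $Z$.
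\end{theo}

Theorem \ref{theo:GMM} does not extend to divisors $K+B+M$ with $M$ nef, and it is natural to ask which property of the moduli part is responsible for abundance on the base. The aim of this article is to show that its Hodge-theoretic origin is enough. No fiber space has to exist above it, and $M$ itself may have no sections at all.

\subsection{Canonical bundle formula}\label{subsec:CBF}
The output of the canonical bundle formula \cite{Kaw98,Ambro04,Kollar} is a \textit{generalized pair} $(X,B,\bM)$ in the sense of \cite{BZ}. It consists of a normal projective variety $X$, an effective $\RR$-divisor $B$, and a nef $\RR$-divisor $M_W$ on a resolution $\pi\colon W\to X$, such that
$$P=K_X+B+\pi_*M_W$$
is $\RR$-Cartier. The \textit{nef part} $\bM$ is the collection of the pull-backs of $M_W$ to all higher models. Write $K_W+B_W+M_W=\pi^*P$. The pair is \textit{klt} (resp.\ \textit{lc}) if the coefficients of $B_W$ are $<1$ (resp.\ $\leq 1$) on all these models.

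Let $\VV$ be a polarized complex variation of Hodge structure on a smooth dense Zariski open set $U\subset X$, and let $F^p$ be a step of its Hodge filtration. Choose $W$ so that $W\setminus U$ is an SNC divisor. Let $\omega$ be the curvature form of the Hodge metric on $\det F^p$, extended by zero to $W$. A non-zero rational section $s$ of $\det F^p$ defines an $\RR$-divisor $M_W$ by the equation of currents
\begin{equation}\label{eq:Hodge-divisor}
dd^c\log\|s\|^2=[M_W]-\omega .
\end{equation}
We call it the \textit{Hodge divisor} of $(\VV,F^p)$. It is the parabolic extension of $\det F^p$. It is nef, compatible with pull-back, and well defined up to linear equivalence (see \S\ref{subsec:Hodge-divisors}). It has rational coefficients if the local monodromies are quasi-unipotent.

A \textit{Hodge nef part} is a finite sum $\bM=\sum a_i\bM_i$, where $a_i\in\RR_{\geq0}$ and $\bM_i$ is the Hodge divisor of some $(\VV_i,F^{p_i})$. We say that it is \textit{of integral origin} if each $\VV_i$ is a direct summand of the complexification of a polarized integral variation. The moduli part of the canonical bundle formula is an example.

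For an $\RR$-Cartier divisor $P$, we let $\knum(P)$ be the largest Iitaka dimension of an effective $\RR$-divisor on a resolution that is numerically equivalent to the pull-back of $P$. We set $\knum(P)=-\infty$ if there is none. We always have $\knum(P)\leq\kappa_\sigma(P)$, where $\kappa_\sigma$ is Nakayama's numerical dimension \cite{Nakayama}. Numerical equivalence cannot be avoided here, since a non-torsion unitary line bundle on an elliptic curve is a Hodge line bundle.

The following well-known example shows that some assumption on $\bM$ is needed.

\begin{exam}\label{exam:nine}
Let $X$ be the blow-up of $\PP^2$ at nine very general points, and let $M=-2K_X$. Then $M$ is nef and $(X,0,M)$ is klt. The divisor $P=K_X+M=-K_X$ is nef, but $\knum(P)=0$ and $\kappa_\sigma(P)=1$.
\end{exam}

On the other hand, a Hodge nef part cannot in general be traded for a boundary.

\begin{exam}\label{exam:Hilbert}
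Let $(X,D)$ be a smooth toroidal compactification of a Hilbert modular surface of neat level. The two factors of the bidisk give variations of weight one, with Hodge divisors $L_1$ and $L_2$. We have $K_X+D\sim_\QQ 2L_1+2L_2$ and $q(X)=0$. We use the following classical facts \cite{vdG}.

There is no non-zero modular form of weight $(m,0)$ with $m>0$. Hence $\knum(L_1)=-\infty$. Through the symmetric square of the variation, $L_1$ descends to a Hodge nef part on the surface of level one, which is rational for the field $\QQ(\sqrt5)$. On that surface the canonical divisor is not pseudo-effective and the nef part is not numerically effective.

Every modular form of non-parallel weight is a cusp form. Hence $D$ lies in the stable base locus of the nef and big divisor $K_X+D+L_1\sim_\QQ 3L_1+2L_2$. So the adjoint divisor of the lc pair $(X,D,L_1)$ is not numerically equivalent to a semiample divisor.
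\end{exam}

\subsection{Main results}
Our main result is the following.

\begin{theo}\label{theo:main}
Let $(X,B,\bM)$ be a generalized pair with a Hodge nef part $\bM=\sum a_i\bM_i$. Suppose that its adjoint divisor $P$ is pseudo-effective.
\begin{enumerate}
\item If the pair is klt, then it has a minimal model $\phi\colon X\dashrightarrow X'$, and $\phi_*P$ is numerically equivalent to a semiample $\RR$-divisor. If $\bM$ is of integral origin, then $\phi_*P$ is semiample.
\item If the pair is lc, the divisor $B$ and the numbers $a_i$ are rational, and the $\VV_i$ have quasi-unipotent local monodromies, then $\knum(P)=\kappa_\sigma(P)$.
\end{enumerate}
\end{theo}

By Example \ref{exam:nine}, neither part holds for arbitrary nef parts. By Example \ref{exam:Hilbert}, the first part does not hold for lc pairs. Note also that (1) allows irrational monodromy exponents. In that case $\bM$ is not given as a combination of nef $\QQ$-divisors, and the existence of a minimal model is part of the assertion.

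The theorem comes from two independent statements. The first belongs to Hodge theory.

\begin{theo}\label{theo:big}
Let $\bM$ be a Hodge nef part on $X$. Then there are a resolution $W$ of $X$, an algebraic fiber space $p\colon W\to S$ onto a smooth projective variety, and a nef $\RR$-divisor $L$ on $S$, such that
\begin{equation}\label{eq:condition}
M_W\equiv p^*L\qquad\text{and}\qquad K_S+jL\ \text{ is big for } j\gg0 .
\end{equation}
If $\bM$ is of integral origin, we can take $M_W\sim_\RR p^*L$.
\end{theo}

Here $S$ may be a point. The second statement is a criterion for arbitrary nef parts.

\begin{theo}\label{theo:criterion}
Let $(X,B,\bM)$ be a generalized klt pair whose adjoint divisor $P$ is pseudo-effective. Suppose that \eqref{eq:condition} holds for some $p\colon W\to S$ and $L$ as above. Then the pair has a minimal model on which $P$ is numerically equivalent to a semiample $\RR$-divisor. If $M_W\sim_\RR p^*L$, then $P$ is semiample on this model.
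\end{theo}

The criterion is sharp; see Remark \ref{rema:sharp}.

\subsection{Comparison with known results}
Theorem \ref{theo:GMM} is an input of our argument, and we do not give a new proof of it. It implies Theorem \ref{theo:main}(1) directly when $\bM$ is the pull-back of a nef and big divisor. This is the case for the moduli part of a klt-trivial fibration whose boundary is effective on the generic fiber, by Ambro \cite{Ambro05}. Such moduli parts are even semiample, by Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT}. Both results use the geometry of the fibers, and Example \ref{exam:Hilbert} shows that they fail for abstract variations. In another direction, the generalized abundance conjecture of Lazi\'c--Peternell \cite{LP} allows any nef divisor but assumes that $K_X+B$ is pseudo-effective. We make no assumption on $K_X+B$.

Positivity theorems for Hodge line bundles underlie the recent proofs of Iitaka's conjecture \cite{OAI-Iitaka,Analytic}, and the passage to the nef reduction of the Hodge line is used in \cite{Analytic}. These works are the closest to Theorem \ref{theo:big}, and we claim no novelty for that theorem in the case of integral origin. For a general complex variation, the monodromy need not be discrete and the fibers of the period map need not be algebraic. In particular the theorem of Brunebarbe--Cadorel \cite{BC}, which requires a generically immersive period map, is not available. We use instead the theorem of Cadorel--Deng--Yamanoi \cite{CDY} on big representations. The last step in the proof of Theorem \ref{theo:criterion} absorbs a small multiple of $P$ into the boundary; this is a familiar device from the base point free theorem and from \cite{LP}.

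We obtain the statements considered in \cite{Schnell,Kim} for all Hodge nef parts. Recall that a cohomology class is \textit{rigid} if it contains a unique closed positive current.

\begin{coro}\label{coro:CP}
Let $(X,B,\bM)$ be as in either part of Theorem \ref{theo:main}, with $X$ smooth.
\begin{enumerate}
\item The divisor $P$ is numerically equivalent to an effective divisor.
\item If $D$ and $mP-D$ are pseudo-effective for some $m>0$, then $\knum(P)\geq\kappa_\sigma(D)$.
\item Let $f\colon X\to Y$ be an algebraic fiber space such that $\knum(P|_F)=0$ for a very general fiber $F$. If $mP-f^*H$ is pseudo-effective for some $m>0$ and some ample $H$, then $\knum(P)=\dim Y$.
\item If $\knum(P)=0$, then the class of $P$ is rigid.
\end{enumerate}
\end{coro}

\begin{proof}
In both cases $\knum(P)=\kappa_\sigma(P)\geq0$. This gives (1). It also gives (2), because $\kappa_\sigma$ does not decrease when a pseudo-effective divisor is added. Statement (3) follows from (2) and easy addition. In (4) we have $\kappa_\sigma(P)=0$. Then $P$ is numerically equivalent to the negative part $N$ of its divisorial Zariski decomposition \cite{Nakayama}. Every closed positive current in the class dominates $[N]$, and so equals $[N]$.
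\end{proof}

We also obtain a statement for the canonical bundle formula in its original generality, where the boundary may have negative horizontal coefficients.

\begin{coro}\label{coro:subpair}
Let $f\colon (V,\Delta)\to X$ be a klt-trivial fibration of projective varieties in the sense of \cite{Ambro04}, with $\Delta$ not necessarily effective on the generic fiber. Write $K_V+\Delta\sim_\QQ f^*P$. Suppose that $(V,\Delta)$ is sub-klt and that the discriminant is effective. If $P$ is pseudo-effective, then it has a good minimal model. If $P$ is nef, then it is semiample.
\end{coro}

\begin{proof}
The canonical bundle formula makes $P$ the adjoint divisor of a generalized klt pair, up to $\QQ$-linear equivalence. Its nef part is the Hodge divisor of an eigenspace in the cohomology of a cyclic cover of the fibers \cite{Kaw98,Ambro04,Kollar}. So it is of integral origin, and Theorem \ref{theo:main}(1) applies. If $P$ is nef, the map to the minimal model is crepant by the negativity lemma.
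\end{proof}

Our argument for lc pairs uses rationality in an essential way, and we leave the remaining case open.

\begin{ques}
Does Theorem \ref{theo:main}(2) hold for real coefficients and arbitrary local monodromies?
\end{ques}

\section{The proof}

\subsection{Strategy of the proof}
The kernel of the curvature of a Hodge line bundle is a holomorphic foliation, whose leaves may be transcendental. We define $S$ by dividing out only its algebraic part. The projective monodromy then descends to a big representation on an open subset of $S$.

The boundary divisors of $S$ are of two kinds. Around a divisor transverse to the foliation, the projective monodromy is trivial, so we can discard it. By \cite{CDY}, the divisor $K_S+D$ is then big, where $D$ is the sum of the remaining components. Along these components the numerical dimension of $L$ drops. Therefore, for large $j$, subtracting $D$ from $K_S+D+jL$ costs only a negligible part of the volume. This gives Theorem \ref{theo:big}; the estimate is postponed to \S\ref{section:volume}.

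For Theorem \ref{theo:criterion}, we first pass to the relative canonical model over $S$, along which the nef part plays no role. There, a small multiple of $P$ together with the nef part is big, and can be replaced by a boundary. The lc case is reduced to the klt case by induction on the dimension.

\subsection{Hodge divisors}\label{subsec:Hodge-divisors}
Let $W$ be a smooth projective variety of dimension $n$, and let $U$ be the complement of an SNC divisor $\sum D_i$. Let $\VV$ be a polarized complex variation on $U$. Replacing $\VV$ by an exterior power, we may assume that $\ell=F^p$ is a line bundle and is the smallest non-zero step of the Hodge filtration.

Put $u_i=-\log|\sigma_i|^2$, where $\sigma_i$ is a section defining $D_i$. If $\alpha_0$ is a K\"ahler form and the metrics are scaled so that the $u_i$ are large, then
$$\omega_P=\alpha_0-\sum dd^c\log u_i$$
is a K\"ahler form of Poincar\'e type on $U$. We use the following standard facts.

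\begin{enumerate}
\item[(H1)] The curvature of $\ell$ is given, up to a positive constant, by $\omega(v,\bar v)=\|\theta_v s\|^2/\|s\|^2$. Here $\theta_vs$ is the class of $\nabla_vs$ modulo $\ell$. By the Schwarz lemma for period maps, $0\leq\omega\leq C\omega_P$ for some constant $C$.
\item[(H2)] The Hodge filtration is algebraic for the regular singular algebraic structure on the flat bundle, and the Hodge metric has moderate growth. See \cite{Schmid}, and \cite{SS,Deng} for complex variations with arbitrary local monodromy.
\item[(H3)] On a smooth quasi-projective variety, $\VV$ is a direct sum $\bigoplus\mathbb{S}_k\otimes H_k$. Here the $\mathbb{S}_k$ are polarized variations on pairwise non-isomorphic irreducible local systems, and the $H_k$ are constant Hodge structures \cite[Proposition 1.13]{Deligne87}.
\end{enumerate}

By (H1) and (H2), the local weights of $\ell$ extend to psh functions on $W$ after adding a multiple of $\sum\log|t_i|^2$, where $t_i$ is a local equation of $D_i$. The Siu decomposition then gives \eqref{eq:Hodge-divisor}.

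\begin{lemm}\label{lemm:mass}
The divisor $M_W$ is nef. If $q\colon W'\to W$ is a surjective morphism of smooth projective varieties, then the current $q^*\omega$ has no mass on divisors. For all smooth closed real $(1,1)$-forms $\beta_1,\ldots,\beta_{n-k}$ on $W$, we have
$$\int_U\omega^k\wedge\beta_1\wedge\cdots\wedge\beta_{n-k}=M_W^k\cdot\{\beta_1\}\cdots\{\beta_{n-k}\}.$$
\end{lemm}

\begin{proof}
The extensions by zero of $T_1=\omega$ and $T_2=C\omega_P-\omega$ are closed positive currents. Their local potentials are bounded above, and they add up to $-C\sum\log u_i+O(1)$. So each potential is at least $-C\sum\log u_i-O(1)$. Hence $T_1$, $T_2$ and their pull-backs by $q$ have zero Lelong numbers. This proves the second assertion. By Demailly's regularization theorem \cite{Demailly}, the classes of $T_1$ and $T_2$ are nef.

Let $\alpha$ be a K\"ahler form. Since the classes are nef, \cite[Proposition 1.20]{BEGZ} gives
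$$\int_U T_1^a\wedge T_2^b\wedge\alpha^c\leq\{T_1\}^a\cdot\{T_2\}^b\cdot\{\alpha\}^c\qquad(a+b+c=n).$$
The sum $T_1+T_2+\alpha=C\omega_P+\alpha$ is of Poincar\'e type, and its volume is the top self-intersection of its class. Thus all these inequalities are equalities. We take $b=0$ and polarize in $\alpha$.
\end{proof}

In particular, Hodge divisors commute with pull-back by surjective morphisms. They also commute with direct images. Indeed, if $\tau\colon U'\to U$ is finite \'etale and $\VV'$ is a variation on $U'$, then $\det F^p(\tau_*\VV')$ is, up to $2$-torsion, the norm of $\det F^p(\VV')$ with the induced metric.

\subsection{The projective monodromy}\label{subsec:monodromy}
We begin the proof of Theorem \ref{theo:big}. We may assume that all $a_i$ are positive, and that all $\VV_i$ are defined on the same open set $U$. As above, we arrange that $\bM_i$ comes from a line bundle $\ell_i$ which is the smallest step of the Hodge filtration of $\VV_i$. Put
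$$\VV=\bigotimes\VV_i,\qquad \ell=\bigotimes\ell_i,\qquad\omega=\sum\omega_i .$$
Then $\ell$ is the smallest step for $\VV$, and $\omega$ is its curvature.

Let $\widetilde U$ be the universal cover of $U$, and let $V$ be the space of flat sections of $\VV$ on it. The line $\ell$ defines an equivariant holomorphic map $\Phi$ from $\widetilde U$ to the space of lines in $V$. By (H1), the kernel of $\omega$ is the kernel of $d\Phi$. Let $V_0\subset V$ be the span of the lines in $\Phi(\widetilde U)$. It is invariant under monodromy, so we obtain a representation
$$\rho\colon\pi_1(U)\to\PGL(V_0).$$

\begin{lemm}\label{lemm:monodromy}
The representation $\rho$ has the following properties.
\begin{enumerate}
\item If $\rho(\gamma)$ fixes $\Phi(x)$ for all $x$ in a non-empty open subset of $\widetilde U$, then $\rho(\gamma)=1$.
\item The identity component of the Zariski closure of the image of $\rho$ is semisimple.
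\item Let $Z\to U$ be a morphism from a smooth connected quasi-projective variety. If $\rho(\pi_1(Z))$ is finite, then $\ell$ is flat along $Z$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) By the identity theorem, every line $\Phi(x)$ is an eigenline of $\gamma$. The eigenvalue is a continuous function of $x$ with finitely many values, so it is constant. Hence $\gamma$ acts on $V_0$ by a scalar.

(2) After a finite \'etale cover, the Zariski closure $H\subset\GL(V)$ of the monodromy group is connected. By (H3) it is reductive, and the isotypic components of $\VV$ are subvariations. The smallest step $\ell$ has rank one, so it lies in one of these components. Then $V_0$ lies in the same component, on which the center of $H$ acts by scalars. Thus the image of $H$ in $\PGL(V_0)$ is a quotient of the adjoint group of $H$.

(3) After a finite \'etale cover, $\pi_1(Z)$ acts on $V_0$ by a character. Then $\ell|_Z$ lies in the corresponding isotypic component of $\VV|_Z$. By (H3), this component has the form $\mathbb{S}\otimes H$ with $\mathbb{S}$ of rank one and $H$ constant, so its Hodge filtration is flat. The line $\ell|_Z$ is a step of this filtration.
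\end{proof}

\subsection{The null foliation}\label{subsec:foliation}
By (H2), the kernel of $d\Phi$ defines an algebraic foliation $\cG$ on $U$. We divide by its maximal algebraically integrable subfoliation (see \cite[\S2.3]{LPT}). This gives a dominant rational map $p\colon U\dashrightarrow S$ with connected general fibers and a foliation $\cG_S$ on $S$, with two properties:
\begin{itemize}
\item $\cG$ is the pull-back of $\cG_S$;
\item no positive-dimensional subvariety through a very general point of $S$ is tangent to $\cG_S$.
\end{itemize}
After shrinking, $p\colon U\to S^\circ$ is a smooth morphism and a topological fiber bundle, and there is a closed subvariety $U'\subset U$ such that $\tau=p|_{U'}$ is finite \'etale, of degree $d$. We choose $S$ to be a smooth projective compactification of $S^\circ$ with SNC boundary. We choose $W$ so that $p$ extends to a morphism $W\to S$.

\smallskip
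\noindent\textit{Descent of the nef part.}
Each $\omega_i$ is closed and semi-positive, and vanishes on the fibers of $p$. Hence $\omega_i=p^*\omega_{S,i}$ for a form $\omega_{S,i}$ on $S^\circ$. The form $d\cdot\omega_{S,i}$ is the curvature of a Hodge line bundle of $\tau_*(\VV_i|_{U'})$. Let $L_i$ be $1/d$ times the corresponding Hodge divisor on $S$. By Lemma \ref{lemm:mass}, $L_i$ is nef and $M_{i,W}\equiv p^*L_i$. We put
$$L=\sum a_iL_i,\qquad L_0=\sum L_i,\qquad\omega_S=\sum\omega_{S,i}.$$
Then $M_W\equiv p^*L$. The form $\omega_S$ represents $L_0$ and is bounded by a Poincar\'e type metric. Its kernel at a general point is $\cG_S$.

Suppose that $\bM$ is of integral origin. On a fiber of $p$, the flat line $\ell_i$ is a complex local subsystem of a polarized integral variation. By \cite[Corollaire 4.2.8]{Deligne71}, its monodromy has finite order, say dividing $m$. Parallel transport along the fibers then gives a holomorphic isometry between $\ell_i^{\otimes md}$ and the pull-back of the norm of $\ell_i^{\otimes m}|_{U'}$. This isometry is algebraic by moderate growth. Therefore $M_{i,W}\sim_\QQ p^*L_i$, and $M_W\sim_\RR p^*L$.

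\smallskip
\noindent\textit{Descent of the monodromy.}
The map $\Phi$ is constant on each connected component of the preimage of a fiber of $p$. The kernel of $\pi_1(U)\to\pi_1(S^\circ)$ preserves each of these components. By Lemma \ref{lemm:monodromy}(1), it lies in the kernel of $\rho$. Hence $\rho$ and $\Phi$ descend to a representation $\rho_S$ of $\pi_1(S^\circ)$ and an equivariant map $\Phi_S$ on the universal cover of $S^\circ$.

The representation $\rho_S$ is \textit{big}: it has infinite image on the fundamental group of the normalization of every positive-dimensional subvariety $Z$ through a very general point. Indeed, suppose that the image is finite. We apply Lemma \ref{lemm:monodromy}(3) to a component of $\tau^{-1}(Z_{\mathrm{reg}})$, and find that $Z$ is tangent to $\cG_S$. This contradicts the choice of $S$.

\subsection{Monodromy around the transverse divisors}\label{subsec:transverse}
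Let $D$ be the sum of those components of $S\setminus S^\circ$ that are invariant under $\cG_S$.

\begin{lemm}\label{lemm:log-big}
The divisor $K_S+D$ is big.
\end{lemm}

\begin{proof}
Let $D'$ be a component of $S\setminus S^\circ$ that is not invariant. Near a general point of $D'$, the foliation is regular and transverse to $D'$. So there are local coordinates $(t,w)$ such that $D'=\{t=0\}$ and $\partial/\partial t$ is tangent to $\cG_S$. On the universal cover of the punctured polydisk, $\Phi_S$ does not depend on $t$. Thus the local monodromy around $D'$ fixes all these values of $\Phi_S$. It is trivial in $\PGL(V_0)$ by Lemma \ref{lemm:monodromy}(1).

It follows that $\rho_S$ extends to $\pi_1(S\setminus D)$, where it is still big. We now use \cite[Theorem A]{CDY}: a smooth quasi-projective variety with a big and Zariski dense representation in a semisimple complex algebraic group is of log general type. By Lemma \ref{lemm:monodromy}(2), this applies to a finite \'etale cover of $S\setminus D$. Such a cover does not change the logarithmic Kodaira dimension.
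\end{proof}

It remains to remove $D$. The following lemma is proved in \S\ref{section:volume}.

\begin{lemm}\label{lemm:volume}
For every ample $\QQ$-divisor $A$ on $S$, the divisor $A+jL_0-D$ is big for $j\gg0$.
\end{lemm}

\begin{proof}[Proof of Theorem \ref{theo:big}]
We may assume that $\dim S>0$. By Lemma \ref{lemm:log-big}, we can write $K_S+D\sim_\QQ A+E$ with $A$ ample and $E$ effective. Then
$$K_S+jL_0\sim_\QQ(A+jL_0-D)+E$$
is big for $j\gg0$. If $a=\min a_i$, then $L-aL_0$ is nef. So $K_S+jL$ is big for $j\gg0$ as well. The remaining assertions were proved in \S\ref{subsec:foliation}.
\end{proof}

\subsection{The proof for klt pairs}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
We may assume that $\pi\colon W\to X$ is a log resolution. Choose an SNC boundary $\Delta$ such that $(W,\Delta)$ is klt and
$$K_W+\Delta+M_W=\pi^*P+E,$$
where $E$ is effective and its support is the whole exceptional divisor. Put
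$$P_W=K_W+\Delta+p^*L.$$
This divisor is numerically equivalent to $\pi^*P+E$, so it is pseudo-effective. In particular, $K_W+\Delta$ is pseudo-effective over $S$.

By Theorem \ref{theo:GMM}, the pair $(W,\Delta)$ has a $\QQ$-factorial good minimal model $(W',\Delta')$ over $S$. Thus there are contractions
$$W'\xrightarrow{\ g\ }Z\xrightarrow{\ q\ }S$$
and a $q$-ample $\RR$-divisor $D_Z$ such that $K_{W'}+\Delta'\sim_\RR g^*D_Z$. Put $N=q^*L$ and $P_Z=D_Z+N$. Since the map $W\dashrightarrow W'$ is over $S$, it is $P_W$-negative. The transform of $P_W$ is $\RR$-linearly equivalent to $g^*P_Z$, so $P_Z$ is pseudo-effective.

We claim that $D_Z+jN$ is big for $j\gg0$. By Theorem \ref{theo:GMM}, the restriction of $K_W+\Delta$ to a general fiber of $p$ is $\RR$-linearly equivalent to an effective divisor. The positivity of the relative Bergman-kernel metric \cite{BP,PT} then shows that $K_{W/S}+\Delta$ is pseudo-effective. (For real $\Delta$, apply this to rational klt boundaries decreasing to $\Delta$.) Hence $D_Z-q^*K_S$ is pseudo-effective. It is also $q$-ample, so its sum with the pull-back of any big divisor on $S$ is big. The claim follows from \eqref{eq:condition} and the identity
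$$D_Z+jN=(D_Z-q^*K_S)+q^*(K_S+jL).$$

Fix such a $j>1$, and write $D_Z+jN\sim_\RR A+G$ with $A$ ample and $G$ effective. For $s>0$ we have
$$(1+s)P_Z\sim_\RR D_Z+sG+H,\qquad H=sA+\big(1-s(j-1)\big)N .$$
If $s$ is small, then $H$ is ample and $(W',\Delta'+sg^*G)$ is klt. Replacing $H$ by a general effective representative, we obtain an ordinary klt pair $(W',\Delta'')$ with
$$\Delta''=\Delta'+g^*(sG+H),\qquad K_{W'}+\Delta''\sim_\RR(1+s)g^*P_Z .$$
By Theorem \ref{theo:GMM}, this pair has a $\QQ$-factorial good minimal model $X'$.

The composition $W\dashrightarrow X'$ is a $P_W$-negative birational contraction, and the transform of $P_W$ is semiample. By the negativity lemma, the numerically trivial divisor $M_W-p^*L$ has a numerically trivial transform on $X'$, and the two have the same pull-back to a common resolution. So $X'$ is also a minimal model for $\pi^*P+E$. It contracts $E$, because $E$ lies in the negative part of this divisor. Therefore $X\dashrightarrow X'$ is a minimal model of $(X,B,\bM)$. The transform of $P$ differs from a semiample divisor by the transform of $M_W-p^*L$. This proves both assertions.
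\end{proof}

Theorems \ref{theo:big} and \ref{theo:criterion} together give Theorem \ref{theo:main}(1).

\begin{rema}\label{rema:sharp}
The bigness in \eqref{eq:condition} is exactly what is needed. Let $L$ be a nef Cartier divisor on a smooth projective $n$-fold $S$, with positive degree on every curve through a very general point. Let $j>2n$. By the bound on the length of extremal rays, every step of a $(K_S+jL)$-MMP is $L$-trivial. Such an MMP cannot end with a Mori fiber space, so $K_S+jL$ is pseudo-effective. Suppose that $K_S+(j+1)L$ is numerically semiample on a minimal model. If it were not big, it would have degree zero on a covering family of curves, and so would $L$. Thus, if the pairs $(S,0,jL)$ satisfy abundance, then $K_S+jL$ is big for $j\gg0$.
\end{rema}

\subsection{The proof for lc pairs}
We call a Hodge nef part \textit{rational} if it satisfies the assumptions of Theorem \ref{theo:main}(2). We first check that this class is stable under adjunction.

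\begin{lemm}\label{lemm:restriction}
Let $\bM$ be a rational Hodge nef part, whose variations are defined outside an SNC divisor on $W$. Let $T$ be a component of this divisor. Then $M_W|_T$ is numerically equivalent to a rational Hodge nef part on $T$.
\end{lemm}

\begin{proof}
We may assume that $\bM$ is the Hodge divisor of a single $(\VV,F^p)$. Take a Kawamata cover $W'\to W$ on which the local monodromies are unipotent, and let $T'$ be a component over $T$. The pull-back of $M_W$ is $\det\overline F^p$, where the bar denotes the canonical extension.

We recall the structure of the limit mixed Hodge structure along $T'$ (see \cite{Schmid,CK} and \cite[\S5]{FF}; these results apply to the real variation $\VV\oplus\overline{\VV}$, and hence to its summand $\VV$). The monodromy weight filtration of the residue along $T'$ induces a filtration of $\overline F^p|_{T'}$ by subbundles. Its graded pieces are the canonical extensions of the $p$-th Hodge bundles of polarized variations with unipotent local monodromies. These variations are defined on the complement in $T'$ of the other boundary components.

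Thus $\det\overline F^p|_{T'}$ is a sum of Hodge divisors. We take its direct image under $T'\to T$, as in \S\ref{subsec:Hodge-divisors}, and divide by the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(2)]
We use induction on $n=\dim X$; the case $n=0$ is trivial. Neither $\knum$ nor $\kappa_\sigma$ changes if we pull back to a resolution and add an effective exceptional divisor. Both are numerical invariants there. So the statement also applies when $\bM$ is a $\QQ$-divisor that is only numerically equivalent to a rational Hodge nef part.

By \cite[Theorem A]{TX}, the existence of minimal models for smooth varieties implies the same for generalized lc pairs with rational nef part. By Theorem \ref{theo:GMM}, we may therefore assume that $P$ is nef. After a dlt modification \cite[\S3]{HL}, we may also assume that the pair is $\QQ$-factorial and dlt. Let $T=\lfloor B\rfloor$. For $0<\eps\leq1$, the divisor $P_\eps=P-\eps T$ is the adjoint divisor of the generalized klt pair $(X,B-\eps T,\bM)$.

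Suppose first that $P_\eps$ is pseudo-effective for some $\eps>0$. Since $2P_{\eps/2}=P+P_\eps$, part (1) of the theorem gives
$$\knum(P)\geq\knum(P_{\eps/2})=\kappa_\sigma(P_{\eps/2})\geq\kappa_\sigma(P),$$
and we are done.

Suppose now that no $P_\eps$ is pseudo-effective. Choose $m>0$ such that $mP$ is Cartier, and an integer $a>2nm$. The divisor
$$P_{1/2}+aP=(1+a)P-\tfrac12T$$
is not pseudo-effective, and it is the adjoint divisor of a generalized klt pair. By \cite[Lemma 4.4]{BZ}, an MMP for it ends with a Mori fiber space $h\colon X'\to Z$. Each contracted ray is $P_{1/2}$-negative, so it is spanned by a curve $C$ with $P_{1/2}\cdot C\geq-2n$ (see \cite[\S3]{HL}). By the choice of $a$, we get $P\cdot C=0$. Hence $mP$ stays nef and Cartier at each step, and the argument repeats. So the MMP is crepant for $P$, and the transform of $P$ is $\QQ$-linearly equivalent to $h^*P_Z$ for a nef $\QQ$-divisor $P_Z$. Moreover, the transform of $T$ is $h$-ample. Therefore some component $T_1$ of $T$ dominates $Z$.

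By generalized adjunction \cite[\S4]{BZ}, $P|_{T_1}$ is the adjoint divisor of a generalized lc pair whose nef part is the restriction of $\bM$. Lemma \ref{lemm:restriction} and the induction hypothesis give $\knum(P|_{T_1})=\kappa_\sigma(P|_{T_1})$. For a nef $\QQ$-divisor, the equality $\knum=\kappa_\sigma$ holds if and only if its nef dimension equals its numerical dimension. These two numbers do not change under surjective pull-back (see \cite{Lehmann} and \cite[\S\S2--3]{LP}). On suitable birational models, both $P|_{T_1}$ and $P$ are pull-backs of $P_Z$. So the equality passes from $P|_{T_1}$ to $P_Z$, and then to $P$.
\end{proof}

\section{Volume asymptotics}\label{section:volume}
In this section we prove Lemma \ref{lemm:volume}. We keep the notation of \S\ref{subsec:foliation} and \S\ref{subsec:transverse}. Let $n=\dim S>0$, and let $r$ be the codimension of $\cG_S$. Then $r\geq1$, and $r$ is the generic rank of $\omega_S$. By Lemma \ref{lemm:mass}, every ample divisor $A$ satisfies
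\begin{equation}\label{eq:rank}
L_0^r\cdot A^{n-r}>0,\qquad L_0^k\cdot A^{n-k}=0\quad\text{for }k>r .
\end{equation}
If $r=n$, then $L_0$ is big and there is nothing to prove. So we assume that $r<n$.

\begin{lemm}\label{lemm:drop}
For every component $D_0$ of $D$ and every ample $\QQ$-divisor $A$, we have
$$L_0^r\cdot A^{n-r-1}\cdot D_0=0 .$$
\end{lemm}

\begin{proof}
Let $\alpha$ be a K\"ahler form in the class of $A$. Let $\Theta$ be the extension by zero of $\omega_S^r\wedge\alpha^{n-r-1}$. It has finite mass, so it is a closed positive current by the Skoda--El Mir theorem. Let $\sigma$ be a section defining $D_0$, and put $u=-\log|\sigma|^2$ for a smooth metric on $\cO_S(D_0)$ with curvature $\vartheta$. Then $dd^cu=\vartheta$ outside $D_0$. By Lemma \ref{lemm:mass}, the intersection number in the statement is $\int\Theta\wedge\vartheta$.

Fix a smooth function $\chi$ on $\RR$ such that $\chi(x)=x$ for $x\leq1$ and $\chi$ is constant for $x\geq2$. For $R>0$, the function $R\chi(u/R)$ is smooth on $S$. Since $\Theta$ is closed, we get
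$$\int\chi'(u/R)\,\Theta\wedge\vartheta=-\frac1R\int\chi''(u/R)\,\Theta\wedge du\wedge d^cu .$$
The left-hand side tends to $\int\Theta\wedge\vartheta$ as $R\to\infty$. For an open set $\Omega\subset S$, put
$$I_R(\Omega)=\frac1R\int_{\Omega\cap\{R\leq u\leq2R\}}\Theta\wedge du\wedge d^cu .$$
It is enough to show that $I_R(S)\to0$. In a relatively compact chart where $D_0=\{t=0\}$, we have
$$du\wedge d^cu\leq C\left(\frac{i\,dt\wedge d\bar t}{|t|^2}+\alpha\right).$$
The term $\alpha$ contributes $O(1/R)$ to $I_R$, so only the first term matters.

Let $\Sigma\subset D_0$ be the set of points where $\cG_S$ is singular or where $D_0$ meets another boundary component. This is a proper closed algebraic subset of $D_0$. Near a point of $D_0\setminus\Sigma$, the divisor $D_0$ is a union of leaves of a regular foliation. So we can choose $t$ to be a first integral of $\cG_S$. The form $\omega_S$ involves only the $r$ conormal directions of $\cG_S$ and their conjugates, and $dt$ is a conormal direction. Hence $\omega_S^r\wedge dt=0$. This shows that $I_R(\Omega)\to0$ for a small neighborhood $\Omega$ of such a point.

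Now cover $\Sigma$ by finitely many charts $(t,w)$ adapted to the SNC divisor $S\setminus S^\circ$. Let $dV_P(w)$ be the Poincar\'e volume form in the variables $w$. Both $\omega_S$ and $\alpha$ are bounded by a Poincar\'e type metric, so
$$\Theta\wedge\frac{i\,dt\wedge d\bar t}{|t|^2}\leq C\,\frac{i\,dt\wedge d\bar t}{|t|^2}\wedge dV_P(w).$$
The integral in $t$ over the region $R\leq u\leq 2R$ is $O(R)$. Thus, for $\Omega=\{|t|<\delta\}\times\Omega_0$, we have
$$\limsup_{R\to\infty}I_R(\Omega)\leq C\int_{\Omega_0}dV_P,$$
where $C$ does not depend on $\Omega_0$. The Poincar\'e volume is finite and $\Sigma$ has measure zero. So the right-hand side is arbitrarily small when $\Omega_0$ is a small neighborhood of $\Sigma$. The rest of $D_0$ is compact, and is covered by finitely many open sets of the previous kind. Hence $I_R(S)\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:volume}]
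Put $N_j=A+jL_0$, and choose an ample divisor $H$ such that $H+D$ is ample. Let $0\leq x\leq1$. As long as $N_j-xD$ is big, \cite[Corollary C]{BFJ} expresses the derivative of the volume through the restricted volumes on the components $D_i$ of $D$:
$$\frac{d}{dx}\vol(N_j-xD)=-n\sum_i\vol_{S|D_i}(N_j-xD).$$
Since $H+xD$ is ample, we have
$$\vol_{S|D_i}(N_j-xD)\leq\vol\big((N_j+H)|_{D_i}\big)=(N_j+H)^{n-1}\cdot D_i .$$
Integrating, we obtain
$$\vol(N_j-D)\geq N_j^n-n\,(N_j+H)^{n-1}\cdot D .$$
By \eqref{eq:rank}, the first term is at least $cj^r$ for some $c>0$. We expand the second term in powers of $j$. The coefficient of $j^k$ is a multiple of $L_0^k\cdot(A+H)^{n-1-k}\cdot D$. For $k>r$ it vanishes by \eqref{eq:rank}, because $D$ is dominated by a multiple of $A+H$. For $k=r$ it vanishes by Lemma \ref{lemm:drop}. Therefore
$$\vol(A+jL_0-D)\geq cj^r-O(j^{r-1}),$$
which is positive for $j\gg0$.
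\end{proof}

\begin{thebibliography}{BFMT25}

\bibitem[Amb04]{Ambro04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

\bibitem[Amb05]{Ambro05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005), 385--403.

\bibitem[BC20]{BC} Y.~Brunebarbe and B.~Cadorel, \emph{Hyperbolicity of varieties supporting a variation of Hodge structure}, Int. Math. Res. Not. (2020), no.~6, 1601--1609.

\bibitem[BEGZ10]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010), 199--262.

\bibitem[BFJ09]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem[BFMT25]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, preprint, 2025.

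\bibitem[BP08]{BP} B.~Berndtsson and M.~P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008), 341--378.

\bibitem[BZ16]{BZ} C.~Birkar and D.-Q.~Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{123} (2016), 283--331.

\bibitem[CDY22]{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem[CK82]{CK} E.~Cattani and A.~Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. \textbf{67} (1982), 101--115.

\bibitem[CP11]{CP} F.~Campana and T.~Peternell, \emph{Geometric stability of the cotangent bundle and the universal cover of a projective manifold}, Bull. Soc. Math. France \textbf{139} (2011), 41--74.

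\bibitem[Del71]{Deligne71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{40} (1971), 5--57.

\bibitem[Del87]{Deligne87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Discrete groups in geometry and analysis, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem[Dem92]{Demailly} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[Den23]{Deng} Y.~Deng, \emph{On the nilpotent orbit theorem of complex variations of Hodge structure}, Forum Math. Sigma \textbf{11} (2023).

\bibitem[FF14]{FF} O.~Fujino and T.~Fujisawa, \emph{Variations of mixed Hodge structure and semipositivity theorems}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 589--661.

\bibitem[HJL26]{HJL} Z.~Hu, Y.~Ji and K.~Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

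\bibitem[HL22]{HL} J.~Han and Z.~Li, \emph{Weak Zariski decompositions and log terminal models for generalized pairs}, Math. Z. \textbf{302} (2022), 707--741.

\bibitem[Kaw98]{Kaw98} Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998), 893--899.

\bibitem[Kim24]{Kim} H.~Kim, \emph{Canonical bundle formula and a conjecture on certain algebraic fiber spaces by Schnell}, arXiv:2412.19769.

\bibitem[Kol07]{Kollar} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.

\bibitem[Leh15]{Lehmann} B.~Lehmann, \emph{Numerical triviality and pseudo-effective divisors}, J. Pure Appl. Algebra \textbf{219} (2015), 5637--5649.

\bibitem[LP20]{LP} V.~Lazi\'c and T.~Peternell, \emph{On generalised abundance, I}, Publ. Res. Inst. Math. Sci. \textbf{56} (2020), 353--389.

\bibitem[LPT18]{LPT} F.~Loray, J.~V.~Pereira and F.~Touzet, \emph{Singular foliations with trivial canonical class}, Invent. Math. \textbf{213} (2018), 1327--1380.

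\bibitem[Nak04]{Nakayama} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[Ope26a]{OAI-abundance} OpenAI, \emph{Log abundance in characteristic zero}, preprint, github.com/openai/math, 2026.

\bibitem[Ope26b]{OAI-Schnell} OpenAI, \emph{Schnell fiber spaces and good canonical models}, preprint, github.com/openai/math, 2026.

\bibitem[Ope26c]{OAI-Iitaka} OpenAI, \emph{Projective Hodge lines and ordinary Iitaka subadditivity}, preprint, github.com/openai/math, 2026.

\bibitem[Pos26]{Analytic} \emph{Positivity of Hodge line bundles and an analytic proof of Iitaka subadditivity}, arXiv:2612.28601.

\bibitem[Sch73]{Schmid} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Sch22]{Schnell} C.~Schnell, \emph{Singular metrics and a conjecture by Campana and Peternell}, arXiv:2202.01295.

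\bibitem[SS22]{SS} C.~Sabbah and C.~Schnell, \emph{Degenerating complex variations of Hodge structure in dimension one}, preprint, 2022.

\bibitem[TX24]{TX} N.~Tsakanikas and L.~Xie, \emph{Remarks on the existence of minimal models of log canonical generalized pairs}, Math. Z. \textbf{307} (2024).

\bibitem[vdG88]{vdG} G.~van der Geer, \emph{Hilbert modular surfaces}, Ergeb. Math. Grenzgeb. (3) \textbf{16}, Springer, 1988.

\end{thebibliography}

\end{document}
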